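# Critical disorder and reentrance in the two-dimensional XY model with random phase shifts

Claude

*Autonomous unpublished manuscript*

## Abstract

The XY model with quenched random phase shifts is compared with a model without disorder. For the Villain interaction with Gaussian shifts of variance $\sigma$, we prove that the averaged correlations and helicity modulus at the Nishimori temperature $T=\sigma J$ are at least those of the pure model at $T=4\sigma J$. This holds on every graph, and the factor four is optimal. On the square lattice it gives $\sigma_c\ge T_{\rm KT}/4J$, where $T_{\rm KT}$ is the pure transition temperature. Known bounds on $T_{\rm KT}$ then give $\sigma_c\ge(\ln2)/6$, and its Monte Carlo value gives $\sigma_c\gtrsim0.33$. The renormalization group prediction is $0<\sigma_c<\pi/8\simeq0.39$. A similar comparison is proved for the cosine interaction. We also show that absence of reentrance is not a general property of the model. For every $\sigma>0$ we construct a periodic planar lattice, with equal couplings, that has quasi-long-range order at $T=\sigma J$ and is paramagnetic at a lower positive temperature.

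## I. Introduction

Random phase shifts frustrate an XY model without pinning its phases. They describe, for example, positional disorder in a Josephson-junction array. The Hamiltonian is

$$H=-J\sum_{\langle ij\rangle}\cos(\theta_i-\theta_j-A_{ij}),\tag{1.1}$$

with independent $A_{ij}$. We work mainly with its Villain form, which decouples exactly into spin waves and a Coulomb gas of vortices among random dipoles. The shifts are then Gaussian, with mean zero and variance $\sigma$. We write $t=T/J$.

What is known in two dimensions falls into three groups.

(i) Rubinstein, Shraiman and Nelson [1] predicted that the ordered phase is destroyed on cooling. Later renormalization group (RG) work removed this reentrance [2–5]. Tang [3] concluded that the critical disorder is nonuniversal and satisfies $0<\sigma_c<\pi/8$. Carpentier and Le Doussal [5] refined the treatment of rare regions. These calculations assume a dilute vortex gas and give no lower bound on $\sigma_c$ for a given lattice model. The stability of the ordered phase has itself been questioned [6], although simulations support it [7].

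(ii) Gauge symmetry gives exact identities on the Nishimori line, $t=\sigma$ for the Villain model. It also shows that order at any temperature implies order on that line [8]. Garban and Spencer [9] proved long-range order on the line in three or more dimensions. We know of no published proof of the two-dimensional ordered phase.

(iii) For the pure model the ordered phase is rigorously established [10,11]. We denote the pure Villain transition temperature by $t_c=T_{\rm KT}/J$.

This paper has two main results. The first carries (iii) over to the disordered model. Let $[\cdot]$ denote the disorder average and $\langle\cdot\rangle^0_t$ the pure thermal average. For integer charges $q_i$ with zero sum, put $O=e^{iq\cdot\theta}$ and $R=q\cdot(-\Delta)^{-1}q$. For the two-point function, $R$ is the effective resistance between the two sites.

**Theorem 1.** *On any finite connected graph, the Villain model at $t=\sigma$ satisfies*

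$$e^{\sigma R}\,\langle O\rangle^0_{4\sigma}\;\le\;[\langle O\rangle]\;\le\;e^{-\sigma R}.\tag{1.2}$$

*Its averaged helicity modulus, for any twist, satisfies*

$$\Upsilon\ge\Upsilon^0(t=4\sigma).\tag{1.3}$$

*For the cosine model with $K=J/T$ and shift density proportional to $e^{K\cos A}$, $[\langle O\rangle]$ is at least the correlation of the pure cosine model in which each bond is replaced by two bonds in series, each of coupling $K/2$.*

On the square lattice this gives

$$\sigma_c\ge t_c/4.\tag{1.4}$$

The second result concerns reentrance.

**Theorem 2.** *For every $\sigma>0$ there are a finite series-parallel network $\mathcal H$ and a number $0<t_1<\sigma$ with the following property. Replace every bond of the square lattice by $\mathcal H$, and give all bonds the same Villain coupling and independent Gaussian shifts of variance $\sigma$. Then the spins on the original sites have quasi-long-range order at $t=\sigma$. At $t=t_1$, $[\,|\langle e^{i(\theta_x-\theta_y)}\rangle|\,]$ decays exponentially in $|x-y|$.*

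Several ingredients are borrowed. Midpoint variables for two replicas underlie the inequalities of Ginibre, of Messager, Miracle-Solé and Pfister, and of Regev and Stephens-Davidowitz [12]. The Bayesian reading of the Nishimori line is standard [13], and square roots of bond weights are familiar from decoding bounds [14]. Yang, Lensky and Jian [15] compared integer replica numbers in related rotor models, and left the one-replica limit open. Our new step is to write the *square* of a partition function as a noisy version of the Nishimori disorder. Theorem 2 has an Ising predecessor in the decorated lattices of Pei [16], and it uses series-parallel amplification in the manner of Moore and Shannon [17].

Section II collects the gauge identities. Theorem 1 is proved in Sec. III and applied to the square lattice in Sec. IV. Theorem 2 is proved in Sec. V, and Sec. VI is a summary. Two lemmas are proved in the appendices.

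## II. Gauge formulation

### A. Bond weights

Angles are integrated with the normalized uniform measure. The Villain and cosine bond weights are the even probability densities

$$v_t(\alpha)=\sum_{k\in\mathbb Z}e^{-tk^2/2+ik\alpha}=\sqrt{\frac{2\pi}{t}}\sum_{n\in\mathbb Z}e^{-(\alpha-2\pi n)^2/2t},\qquad c_K(\alpha)=\frac{e^{K\cos\alpha}}{I_0(K)}.\tag{2.1}$$

Orient the bonds and write $\nabla\theta_e=\theta_i-\theta_j$ for $e=(i,j)$. For a weight $w$, define

$$Z^q_w(A)=\int d\theta\;e^{iq\cdot\theta}\prod_e w(A_e-\nabla\theta_e),\qquad Z_w=Z_w^{q=0}.\tag{2.2}$$

Then $\langle O\rangle_w=Z_w^q/Z_w$ and $\int Z_w\,dA=1$. On the Nishimori line, each $A_e$ has the density $w$ itself.

### B. Nishimori identities

Let the shifts have density $w$. We have $Z^q_w(A-\nabla\chi)=e^{-iq\cdot\chi}Z^q_w(A)$. Substitute $A\to A-\nabla\chi$ in a disorder average and integrate over $\chi$. For gauge-invariant $f$ this gives $[f]=\int Z_wf\,dA$. For any second weight $w'$ it gives [8]

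$$[\langle O\rangle_{w'}]=\int\overline{Z_w^q}\,\langle O\rangle_{w'}\,dA=\big[\,\overline{\langle O\rangle_w}\,\langle O\rangle_{w'}\big].\tag{2.3}$$

In particular,

$$Q\equiv[\langle O\rangle_w]=\big[\,|\langle O\rangle_w|^2\big]=\int\frac{|Z_w^q|^2}{Z_w}\,dA.\tag{2.4}$$

Now draw hidden phases $\theta^*$ uniformly and observe the data $D=\nabla\theta^*+A$. The density of $D$ is $Z_w$. The conditional law of $\theta^*$ is the Gibbs measure with shifts $D$. Hence $Q=\mathbb E\,|\mathbb E(O^*|D)|^2$, where $O^*=e^{iq\cdot\theta^*}$. The inequalities of Jensen and of Cauchy–Schwarz give two properties.

**(P1)** The quantity $Q$ cannot increase if the data are replaced by a randomized function of the data. Deleting bonds and adding independent noise are examples.

**(P2)** For any function $g(D)$, $Q\ge|\mathbb E(O^*\bar g)|^2/\mathbb E|g|^2$.

## III. Comparison with the pure model

### A. Product of two bond weights

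Let $(w,u)$ be either $(v_\sigma,v_{2\sigma})$ or $(c_K,c_{K/2})$, and let $b=u*u$. In the Villain case $b=v_{4\sigma}$. In the cosine case $b$ is the weight of two bonds of coupling $K/2$ in series.

We claim that for each angle $\varphi$ there is a *positive* measure $\lambda_\varphi$ such that

$$u(\alpha)\,u(\alpha-\varphi)=\int w(\alpha-\eta)\,\lambda_\varphi(d\eta).\tag{3.1}$$

Integration over $\alpha$ shows that the mass of $\lambda_\varphi$ must be $b(\varphi)$.

For the Villain weight, insert the Gaussian sums (2.1) and use $y^2+(y-x)^2=2(y-x/2)^2+x^2/2$ with $x=\varphi+2\pi l$. This gives

$$v_{2\sigma}(\alpha)\,v_{2\sigma}(\alpha-\varphi)=\sqrt{\frac{2\pi}{4\sigma}}\sum_{l\in\mathbb Z}e^{-(\varphi+2\pi l)^2/8\sigma}\;v_\sigma\!\Big(\alpha-\frac{\varphi+2\pi l}{2}\Big),\tag{3.2}$$

which has the required form.

For the cosine weight, the left side of (3.1) is proportional to $f(z)=\exp{\rm Re}(ze^{-i\alpha})$ at the point $z=\tfrac K2(1+e^{i\varphi})$. This point lies in the disk $|z|\le K$, and $\Delta f=f$. Start a planar Brownian motion at $z$, and let it exit the disk at time $\tau$ and angle $\Theta$. Optional stopping gives

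$$f(z)=\mathbb E\big(e^{-\tau/2}e^{K\cos(\alpha-\Theta)}\big).\tag{3.3}$$

The law of $(\tau,\Theta)$ does not depend on $\alpha$, so (3.1) follows. Representations of this kind go back to Hartman and Watson [18].

### B. Correlations

Take two replicas $\theta$ and $\theta+\chi$ with weight $u$. Apply (3.1) to every bond, with $\alpha=A_e-\nabla\theta_e$ and $\varphi=\nabla\chi_e$. Define the positive measure

$$\Lambda(d\eta)=\int d\chi\prod_e\lambda_{\nabla\chi_e}(d\eta_e).$$

Its total mass is the pure partition function $Z_b(0)$. Integration over $\theta$ gives

$$Z_u^q(A)\,Z_u(A)=\int\Lambda(d\eta)\,Z_w^q(A-\eta),\qquad Z_u(A)^2=\int\Lambda(d\eta)\,Z_w(A-\eta).\tag{3.4}$$

The second identity says that disorder distributed in proportion to $Z_u^2$ is the Nishimori disorder plus an independent noise $\eta$.

The Cauchy–Schwarz inequality with respect to $\Lambda$ now gives

$$|Z_u^q(A)|^2=\frac{|Z_u^q(A)Z_u(A)|^2}{Z_u(A)^2}\le\int\Lambda(d\eta)\,\frac{|Z_w^q(A-\eta)|^2}{Z_w(A-\eta)}.\tag{3.5}$$

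Integrate over $A$. By (2.4), the right side becomes $Z_b(0)\,Q$. On the left, the integral over each $A_e$ convolves the two replica weights into $b$, and the result is $Z_b^q(0)$. Therefore

$$Q\ge Z_b^q(0)/Z_b(0).\tag{3.6}$$

This proves the cosine part of Theorem 1. It also proves the Villain lower bound without the factor $e^{\sigma R}$.

### C. Spin waves

The noise $\eta$ contains a spin-wave part, which can be removed. In the Villain case we regard $\eta$ as a real vector. By (3.2), $x=2\eta=\nabla\chi+2\pi l$ has weight $e^{-\|x\|^2/8\sigma}$ under $\Lambda$. The set of such $x$ is invariant under adding any real gradient. So the projection of $\eta$ on gradients is a centered Gaussian, of variance $\sigma$ per mode. It is independent of the orthogonal part $\eta_\perp$.

Let $h$ be the gradient field with $h\cdot\nabla\chi=q\cdot\chi$ for all real $\chi$. Then $\|h\|^2=R$. By gauge covariance,

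$$f(\eta)=e^{ih\cdot\eta}Z_w^q(A-\eta)$$

depends only on $\eta_\perp$. The first identity in (3.4) becomes

$$Z_u^q(A)Z_u(A)=\int\Lambda(d\eta)\,e^{-ih\cdot\eta}f(\eta)=e^{-\sigma R/2}\int\Lambda(d\eta)\,f(\eta).\tag{3.7}$$

Since $|f(\eta)|=|Z_w^q(A-\eta)|$, we may apply Cauchy–Schwarz to the last integral instead. The left side of (3.5) then gains the factor $e^{\sigma R}$. This proves the lower bound in (1.2).

For the upper bound, write the Gibbs measure in the variable $x=\nabla\theta+2\pi l$, which has weight $e^{-\|x-A\|^2/2\sigma}$. The observable $O$ equals $e^{ih\cdot x}$ times a function of $x_\perp$ of modulus one. Averaging over the gradient part gives $|\langle O\rangle|\le e^{-\sigma R/2}$ for every $A$. Equation (2.4) then gives $Q\le e^{-\sigma R}$.

### D. Helicity modulus

Let $g$ be a real field on the bonds. Define

$$k=-\big[\partial_s^2\ln Z_w(A+sg)\big]_{s=0},\qquad k^0=-\partial_s^2\ln Z_b(sg)\big|_{s=0}.$$

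The helicity modulus is the temperature times $k/\|g\|^2$, and likewise for $k^0$. By gauge invariance, $k=\int(\partial_sZ_w)^2/Z_w\,dA$.

The second identity in (3.4) and Cauchy–Schwarz give

$$\int\Lambda(d\eta)\sqrt{Z_w(A-\eta)\,Z_w(A+sg-\eta)}\le Z_u(A)\,Z_u(A+sg).$$

Integrating over $A$, we obtain

$$\int\sqrt{Z_w(A)\,Z_w(A+sg)}\;dA\le\frac{Z_b(sg)}{Z_b(0)}.\tag{3.8}$$

The left side is $1-ks^2/8+o(s^2)$, and the right side is $1-k^0s^2/2+o(s^2)$. Hence $k\ge4k^0$. The two temperatures are $\sigma J$ and $4\sigma J$, so this is (1.3). The proof of Theorem 1 is complete.

### E. The factor four

On a tree, $\langle O\rangle^0_{4\sigma}=e^{-2\sigma R}$, and both bounds in (1.2) are equalities.

A ring of $r$ bonds shows that 4 cannot be replaced in (1.3) by any $c<4$. For a uniform twist,

$$1-\Upsilon/J=[{\rm Var}(2\pi n)]/rt,$$

where $n$ is the thermal winding number. Put $y=r\sigma$ and let $y\to0$. In the pure model at $t=c\sigma$, this deficit is $O(y^{-1}e^{-2\pi^2/cy})$. In the disordered model, the flux lies within $y$ of $\pi$ with probability at least ${\rm const}\cdot y^{1/2}e^{-\pi^2/2y}$. On that event two windings have comparable weights. The disordered deficit is therefore at least ${\rm const}\cdot y^{-1/2}e^{-\pi^2/2y}$, which is the larger of the two when $c<4$.

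## IV. The ordered phase on the square lattice

### A. Villain interaction

Let $G_t(x)$ be the pure two-point function, obtained as the limit of boxes with free boundaries. We use the following results of Aizenman, Harel, Peled and Shapiro [11]. The function $G_t$ is nonincreasing in $t$. At each $t$, either it decays exponentially, or

$$\sum_{|x|_1=L}G_t(x)\ge1\quad\text{for all }L.\tag{4.1}$$

The second alternative holds at $t=\frac23\ln2$. The transition temperature $t_c$ is the supremum of the $t$ for which (4.1) holds.

We say that a disordered model has quasi-long-range order if the corresponding sums of its averaged correlation stay bounded away from zero. We let $\sigma_c$ be the supremum of the $\sigma$ for which this happens at some temperature.

By (P1), the averaged correlation at $t=\sigma$ increases with the box. Call its limit $C_\sigma(x)$. The resistance in a box is at least that of the infinite lattice, which is $\pi^{-1}\ln|x|+O(1)$. Equation (1.2) therefore gives, for every $\sigma$,

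$$c_1|x|^{\sigma/\pi}\,G_{4\sigma}(x)\le C_\sigma(x)\le c_2|x|^{-\sigma/\pi},\tag{4.2}$$

with positive constants depending on $\sigma$.

For $4\sigma<t_c$, Eqs. (4.1) and (4.2) imply quasi-long-range order. This proves (1.4), and in particular

$$\sigma_c\ge\tfrac16\ln2\simeq0.1155.\tag{4.3}$$

The Monte Carlo value $1/t_c=0.7524(7)$ [19] turns (1.4) into $\sigma_c\gtrsim0.33$. This is about 85% of the RG upper limit $\pi/8$.

Equation (4.2) also controls the decay exponent. If $G_{4\sigma}$ decays with exponent $\eta^0(4\sigma)$ and $C_\sigma$ with exponent $\eta$, then

$$0\le\eta-\frac\sigma\pi\le\eta^0(4\sigma)-\frac{4\sigma}{2\pi}.\tag{4.4}$$

Thus the vortex contribution to the exponent is at most that of the pure model at four times the temperature.

The number $\pi/8$ also appears naturally. The Nelson–Kosterlitz relation [20] for the pure ordered phase reads $\Upsilon^0\ge2T/\pi$. Inserted in (1.3), it gives $\sigma J/\Upsilon\le\pi/8$ for $\sigma<t_c/4$.

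### B. Cosine interaction

The following lemma, proved in Appendix A, transfers the ordered phase to other models.

**Lemma 1.** *For every $\sigma_0>0$ there is $c_0>0$ with the following property. Suppose a probability law $p$ on the circle has real Fourier coefficients $\hat p(k)\ge e^{-c_0k^2}$ for all $k$. Then $v_{\sigma_0}=p*\rho$ for some probability density $\rho$.*

From now on fix $\sigma_0<t_c/4$ and the corresponding $c_0$.

The Bessel recurrence and $I_{k+1}\le I_k$ give $I_k/I_{k-1}\ge(1+2k/K)^{-1}$. Hence $\hat c_K(k)\ge e^{-2k^2/K}$. For $K\ge2/c_0$, Lemma 1 and (P1) show that the cosine model on its Nishimori line has correlations at least $C_{\sigma_0}(x)$. It therefore has quasi-long-range order.

## V. Reentrance

### A. Two-terminal networks

Consider a finite network with two terminals whose phases differ by $\varphi$. Integrating out its internal spins leaves a normalized weight for $\varphi$. Its Fourier coefficients are

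$$g_k=\langle e^{ik\varphi}\rangle,$$

computed in the isolated network. The $g_k$ multiply when networks are joined in series. The weights multiply, up to normalization, when they are joined in parallel. A chain of $\ell$ bonds has weight $v_{\ell t}(\varphi-B)$, where $B$ is Gaussian with variance $\ell\sigma$.

We write $Q_k=[g_k]=[\,|g_k|^2]$ for the values at $t=\sigma$. We first build a unit for which $[\,|g_1|^2]$ *decreases* on cooling, and then amplify this effect.

### B. A unit that loses coherence on cooling

Many long chains in parallel act as a single cosine bond with a Gaussian complex coupling. Let $\zeta$ be a standard complex Gaussian, with $\mathbb E|\zeta|^2=1$.

**Lemma 2.** *Join $n$ chains of length $\ell$ in parallel, and let $\ell\to\infty$ with $t$ bounded away from zero. Suppose that $ne^{-\ell t}\to\lambda$ and $ne^{-\ell(t+\sigma)/2}\to\mu$, both finite. Then the weight converges in law, in the uniform norm, to the normalized weight $\exp{\rm Re}(ze^{-i\varphi})$ with $z=2\mu+2\sqrt\lambda\,\zeta$.*

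The proof is in Appendix B.

Take constants $K,\varepsilon>0$, to be fixed shortly, and put $t_1=\sigma-\ell^{-2}$. The unit $\mathcal X$ consists of two families of chains, all in parallel:

- $\lceil\frac K2e^{\ell\sigma}\rceil$ chains of length $\ell$;
- $\lceil\frac14\varepsilon^2K^2e^{\ell^3t_1}\rceil$ chains of length $\ell^3$.

The first family has $\lambda=\mu=K/2$ at both temperatures, because $\ell(\sigma-t_1)\to0$. For the second family $\ell^3(\sigma-t_1)\to\infty$. It has $\lambda=\mu=0$ at $t=\sigma$, while $\lambda=\varepsilon^2K^2/4$ and $\mu=0$ at $t=t_1$. The limiting couplings of $\mathcal X$ are therefore

$$z_0=K+\sqrt{2K}\,\zeta\quad(t=\sigma),\qquad z_1=K+\sqrt{2K+\varepsilon^2K^2}\,\zeta\quad(t=t_1).\tag{5.1}$$

Cooling switches on a random coupling of zero mean.

Let $r(x)=I_1(x)/I_0(x)$ and $F_j=\mathbb E\,r(|z_j|)^2$. We claim that $F_1<F_0$ for suitable $\varepsilon$ and $K$.

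As $x\to\infty$, $x(1-r(x)^2)\to1$. Also $\mathbb P(|z_0|<K/2)\le e^{-K/8}$. Dominated convergence for $F_0$ and Fatou's lemma for $F_1$ give, as $K\to\infty$,

$$K(1-F_0)\to1,\qquad\liminf K(1-F_1)\ge\mathbb E\,|1+\varepsilon\zeta|^{-1}.\tag{5.2}$$

For $y<1$, apply Parseval's identity to $(1+ye^{i\alpha})^{-1/2}$. It shows that the angular mean of $|1+ye^{i\alpha}|^{-1}$ is at least $1+y^2/4$. Since $\mathbb P(\varepsilon|\zeta|\ge1)=e^{-1/\varepsilon^2}$, the last expectation in (5.2) exceeds 1 for small $\varepsilon$. Fix such an $\varepsilon$, and then a large $K$. This proves the claim.

Uniform convergence of the weights implies convergence of the $g_k$, uniformly in $k$. In the limit, $|g_k|=I_k(|z|)/I_0(|z|)\le r(|z|)$ for $k\ge1$. Hence $Q_1\to F_0$, and $\sup_{k\ge1}[\,|g_k|^2]$ tends to $F_0$ at $t=\sigma$ and to $F_1$ at $t=t_1$. By (2.3) and Cauchy–Schwarz,

$$\limsup_{\ell\to\infty}\;\sup_{k\ge1}\big|[g_k(t_1)]\big|\le\sqrt{F_0F_1}.$$

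Choose $\gamma$ with $\sqrt{F_0F_1}<\gamma<F_0$, and fix $\ell$ large. The unit then satisfies

$$\big[\,|g_k(t_1)|^2\big]\le\gamma,\quad\big|[g_k(t_1)]\big|\le\gamma\quad(k\ne0),\qquad\gamma<Q_1^{\mathcal X}<1.\tag{5.3}$$

### C. Amplification

Let the string $\mathcal S$ consist of $m$ copies of $\mathcal X$ and one ordinary bond, all in series. Its terminals are joined by a path of $L=m\ell+1$ bonds. At $t=\sigma$,

$$Q_*\equiv Q_1^{\mathcal S}=e^{-\sigma}(Q_1^{\mathcal X})^m.$$

Put $M=2/c_0$. Let $\mathcal H$ consist of $N=\lceil M/Q_*\rceil$ copies of $\mathcal S$ in parallel. By (5.3),

$$N\gamma^m\to0,\qquad L/N\to0\qquad(m\to\infty).\tag{5.4}$$

We show that $\mathcal H$ has the properties stated in Theorem 2 when $m$ is large.

### D. Exponential decay at $t_1$

Write the weight of the $j$th string as $1+f_j(\varphi)$. For $k\ne0$, its Fourier coefficients satisfy

$$|[g_k]|\le\gamma^me^{-t_1k^2/2},\qquad[\,|g_k|^2]\le\gamma^me^{-t_1k^2}.$$

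The strings are independent. Summing over $k$, we find

$$\Big[\big\|\textstyle\sum_jf_j\big\|_\infty\Big]\le C\big(N\gamma^m+\sqrt{N\gamma^m}\big),\qquad\Big[\textstyle\sum_j\|f_j\|_\infty^2\Big]\le CN\gamma^m,\tag{5.5}$$

with $C$ depending only on $t_1$. By (5.4), $\sum_j\ln(1+f_j)$ tends to zero in probability, uniformly in $\varphi$. If $W$ is the weight of $\mathcal H$ and $p=1-\min W/\max W$, it follows that $[p]\to0$.

The spins on the original sites have Gibbs weight $\prod_eW_e(\nabla\theta_e)$, with independent $W_e$. Expand each factor as $\min W_e+(W_e-\min W_e)$, and call the bond open when the second term is chosen. Given the spins, the bonds are open independently, each with probability at most $p_e$.

Given the open bonds, each cluster can be rotated freely. So $|\langle e^{i(\theta_x-\theta_y)}\rangle|$ is at most the probability of an open path from $x$ to $y$. Summing over self-avoiding paths and averaging over the disorder gives

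$$\big[\,|\langle e^{i(\theta_x-\theta_y)}\rangle|\,\big]\le\sum_{n\ge|x-y|_1}4\cdot3^{n-1}[p]^n.\tag{5.6}$$

This bound holds in every finite volume. It decays exponentially once $[p]<1/3$. By continuity of $[p]$, the decay persists in an interval of temperatures around $t_1$.

### E. Order at $t=\sigma$

We first bound all harmonics of $\mathcal H$. In the notation of Sec. II B, let $\varphi^*$ be the hidden phase difference between the terminals. For a group of strings, let $\hat g_k$ be the conditional mean of $e^{ik\varphi^*}$ given the data of that group. Then $\hat g_ke^{-ik\varphi^*}$ has mean $Q_k$ and mean square modulus $Q_k$. These variables are independent for disjoint groups.

Apply (P2) to the sum of the $\hat g_1$ of $n$ single strings. For $n$ strings in parallel this gives

$$Q_1\ge\frac{n^2Q_*^2}{nQ_*+n(n-1)Q_*^2}\ge\frac{nQ_*}{1+nQ_*}.\tag{5.7}$$

Apply (P2) next to a product over disjoint groups $i$, with harmonics $k_i$. This gives

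$$Q^{\mathcal H}_{\sum_ik_i}\ge\prod_iQ^{(i)}_{k_i}.\tag{5.8}$$

For $1\le k\le N$, use $k$ groups of $\lfloor N/k\rfloor\ge N/2k$ strings, each with $k_i=1$. Then

$$Q_k^{\mathcal H}\ge(1+2k/M)^{-k}\ge e^{-c_0k^2}.$$

For $k>N$, use the $N$ single strings, with $0\le k_i\le2k/N$. By (P1), each string does at least as well as one path of length $L$, for which $Q_j=e^{-\sigma Lj^2}$. Then

$$Q_k^{\mathcal H}\ge e^{-4\sigma Lk^2/N}.$$

By (5.4), we conclude that $Q_k^{\mathcal H}\ge e^{-c_0k^2}$ for all $k$ when $m$ is large.

Now process the data on the decorated lattice. For each copy of $\mathcal H$, draw a value of $\varphi$ from its isolated Gibbs measure, using the observed data as shifts. The result is $\nabla\theta^*_e$ plus an error. The errors are independent of one another and of $\theta^*$, and their Fourier coefficients are $Q_k^{\mathcal H}$.

By Lemma 1, adding further independent noise makes the error density exactly $v_{\sigma_0}$. We have then produced the data of the square-lattice Villain model on its Nishimori line at $\sigma_0$. By (P1),

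$$\big[\langle e^{i(\theta_x-\theta_y)}\rangle\big]_{t=\sigma}\ge C_{\sigma_0}(x-y).\tag{5.9}$$

Since $\sigma_0<t_c/4$, Sec. IV A gives quasi-long-range order. This proves Theorem 2.

### F. No general comparison below the Nishimori line

Lemma 2 also explains why Theorem 1 does not extend to lower temperatures. Fix any $t<\sigma$, and put $\lceil\lambda e^{\ell t}\rceil$ chains of length $\ell$ in parallel with one ordinary bond. As $\ell\to\infty$, the chains contribute the coupling $2\sqrt\lambda\,\zeta$. If we then let $\lambda\to\infty$, we get $g_1\to\zeta/|\zeta|$, so $[g_1]\to0$.

By Ginibre's inequality, the pure model on the same graph at any temperature $t'$ has correlation at least $e^{-t'/2}$. So for $t<\sigma$, no pure Villain model bounds the averaged correlation from below on all graphs.

## VI. Summary

On the Nishimori line, the Villain model with Gaussian phase shifts is at least as ordered as the pure model at four times the temperature. The comparison is exact and needs no assumption on the vortex density. On the square lattice it establishes the ordered phase for all $\sigma<T_{\rm KT}/4J$. It thus replaces the lower limit zero in Tang's range for $\sigma_c$ by a number which, according to simulations of the pure model, lies close to his upper limit $\pi/8$.

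Reentrance does occur on suitable periodic planar lattices, for arbitrarily weak disorder and with equal couplings. Its cause is that long frustrated paths, which are thermally inactive at the Nishimori temperature, become active on cooling. Absence of reentrance therefore cannot follow from the symmetry, the dimension and the law of the phase shifts alone.

Three questions are not settled here. We have not determined the square-lattice phase boundary away from the Nishimori line, and Theorem 2 does not assert reentrance on that lattice. We have not proved the upper limit $\pi/8$. Finally, the cosine interaction with exactly Gaussian shifts has no Nishimori line and is not covered.

## Appendix A: Completing a noise to a Gaussian

To prove Lemma 1, define

$$\rho(\alpha)=\sum_k\frac{e^{-\sigma_0k^2/2}}{\hat p(k)}\,e^{ik\alpha}.$$

For $c_0<\sigma_0/2$ the series converges absolutely. Its sum is real, has integral one, and satisfies $p*\rho=v_{\sigma_0}$. Since $e^{-c_0k^2}\le\hat p(k)\le1$,

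$$\|\rho-v_{\sigma_0}\|_\infty\le\sum_ke^{-\sigma_0k^2/2}\big(e^{c_0k^2}-1\big).\tag{A1}$$

The right side tends to zero with $c_0$, while $\min v_{\sigma_0}>0$. Hence $\rho>0$ for small $c_0$.

## Appendix B: Many long chains in parallel

To prove Lemma 2, put $a=e^{-\ell t/2}$. By (2.1), uniformly in the angles,

$$\ln v_{\ell t}(\varphi-B_j)=2a\cos(\varphi-B_j)-a^2-a^2\cos2(\varphi-B_j)+O(a^3).\tag{B1}$$

Sum over the $n$ chains. The constant is removed by normalization, and the remainder is $O(na^3)\to0$.

The second harmonic has amplitude $a^2\sum_je^{2iB_j}$. Its mean is $na^2e^{-2\ell\sigma}$ and its variance is at most $na^4$. Both tend to zero.

The first harmonic is ${\rm Re}(ze^{-i\varphi})$ with $z=2a\sum_je^{iB_j}$. The mean of $z$ is $2nae^{-\ell\sigma/2}\to2\mu$, and its variance tends to $4\lambda$. Its covariance becomes isotropic because $[e^{iB_j}]$ and $[e^{2iB_j}]$ tend to zero. The summands are independent and bounded by $2a\to0$. Lindeberg's theorem therefore gives $z\to2\mu+2\sqrt\lambda\,\zeta$ in law.

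## References

[1] M. Rubinstein, B. Shraiman, and D. R. Nelson, Phys. Rev. B **27**, 1800 (1983).

[2] T. Nattermann, S. Scheidl, S. E. Korshunov, and M. S. Li, J. Phys. I (France) **5**, 565 (1995); M.-C. Cha and H. A. Fertig, Phys. Rev. Lett. **74**, 4867 (1995).

[3] L.-H. Tang, Phys. Rev. B **54**, 3350 (1996), cond-mat/9602162.

[4] S. Scheidl, Phys. Rev. B **55**, 457 (1997).

[5] D. Carpentier and P. Le Doussal, Nucl. Phys. B **588**, 565 (2000).

[6] C. Mudry and X.-G. Wen, cond-mat/9712146.

[7] V. Alba, A. Pelissetto, and E. Vicari, arXiv:0901.4682 and arXiv:1001.3737.

[8] Y. Ozeki and H. Nishimori, J. Phys. A **26**, 3399 (1993); H. Nishimori, cond-mat/0201056.

[9] C. Garban and T. Spencer, arXiv:2109.01617.

[10] J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981); D. van Engelenburg and M. Lis, arXiv:2110.09465.

[11] M. Aizenman, M. Harel, R. Peled, and J. Shapiro, arXiv:2110.09498, Sec. 1.

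[12] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970); A. Messager, S. Miracle-Solé, and C. Pfister, *ibid.* **58**, 19 (1978); O. Regev and N. Stephens-Davidowitz, SIAM J. Discrete Math. **31**, 749 (2017).

[13] Y. Iba, J. Phys. A **32**, 3875 (1999).

[14] E. Dennis, A. Kitaev, A. Landahl, and J. Preskill, J. Math. Phys. **43**, 4452 (2002).

[15] Z. Yang, Y. D. Lensky, and C.-M. Jian, arXiv:2609.30377.

[16] Y. R. Pei, arXiv:2609.37479.

[17] E. F. Moore and C. E. Shannon, J. Franklin Inst. **262**, 191 (1956).

[18] P. Hartman and G. S. Watson, Ann. Probab. **2**, 593 (1974).

[19] M. Hasenbusch, M. Marcu, and K. Pinn, hep-lat/9404016; see also hep-lat/9609045.

[20] D. R. Nelson and J. M. Kosterlitz, Phys. Rev. Lett. **39**, 1201 (1977).
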